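\documentclass[10pt,leqno]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{indentfirst}
\numberwithin{equation}{section}

\newtheorem{statement}{}[section]
\newtheorem{theorem}[statement]{Theorem}
\newtheorem{lemma}[statement]{Lemma}
\newtheorem{proposition}[statement]{Proposition}
\newtheorem{definition}[statement]{Definition}

\newcommand\R{\mathbb R}
\newcommand\B{\mathbb B}
\newcommand\Bb{\overline{\mathbb B}}
\newcommand\e{{\rm e}}
\newcommand\eps{\varepsilon}
\newcommand\dist{{\rm dist}}
\newcommand\qed{\hfill $\square$}
\renewcommand\Re{{\rm Re}\,}
\renewcommand\Im{{\rm Im}\,}

\title{\bf Improved fractal Weyl bounds for hyperbolic manifolds with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent{\bf Abstract.} \emph{We count the resonances of a geometrically finite hyperbolic manifold to the right of the line $\Re s = \delta/2$, where $\delta$ is the dimension of the limit set. In every dimension, and for cusps of any rank, their number is smaller by a power than the fractal Weyl exponent allows. This answers a question of Naud, Pohl and Soares. For surfaces, there are $O(T^{1 + 2(\delta - \sigma) + \eps})$ resonances with $\Re s \geq \sigma$ and $|\Im s| \leq T$, which is the exponent found by Dyatlov when there is no cusp.}
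\bigskip

\section{Introduction}

Let $\Gamma$ be a discrete, torsion-free, non-elementary and geometrically finite group of isometries of ${\mathbb H}^{n+1}$, such that $X = \Gamma \backslash {\mathbb H}^{n+1}$ has infinite volume. We denote by $\Lambda$ its limit set, by $\delta$ its critical exponent, which is also the Hausdorff dimension of $\Lambda$ (\cite{Sul84}), and by $\kappa$ the largest rank of a cusp ($\kappa = 0$ if there is none). The resolvent $R_X (s) = (\Delta_X - s (n - s))^{-1}$ extends meromorphically from $\Re s > n/2$ to the whole plane (\cite{GM}, Theorem~1.1). Its poles are the \emph{resonances} of $X$. We are concerned with the numbers $M (\sigma, T)$ and $N (\sigma, T)$ of resonances with $\Re s \geq \sigma$ and, respectively, $|\Im s - T| \leq 1$ and $|\Im s| \leq T$.

When $X$ has no cusp, one has the \emph{fractal Weyl bound} $M (\sigma, T) = O (T^\delta)$ (\cite{Zw}, \cite{GLZ}, \cite{DD}). F.~Naud (\cite{Naud}) discovered, for surfaces, that the corresponding exponent $1 + \delta$ for $N (\sigma, T)$ can be lowered as soon as $\sigma > \delta/2$. S.~Dyatlov (\cite{Dy}) then proved in every dimension that
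\begin{equation} \label{dyatlov}
M (\sigma, T) = O (T^{2 (\delta - \sigma) + \eps}), \qquad \delta/2 < \sigma \leq \delta .
\end{equation}
For surfaces without cusps, further gains were obtained in \cite{So23}, \cite{Cu} and \cite{So26}.

With cusps, the trapped set is not compact, and these proofs do not apply. The general bounds that we know in the literature are $N (\sigma, T) = O (T^{n + 2})$ (\cite{BG}) and, for surfaces, $O (T^2)$ (\cite{GZ}). For subgroups of finite index in Hecke triangle groups, Naud, Pohl and Soares (\cite{NPS}) announced $M (\sigma, T) = O (T^{\delta + \eps})$. They raised in the same paper the problem of obtaining improved bounds, of the type of \cite{Naud} and \cite{Dy}, in the presence of cusps. We solve this problem.
\smallskip

Sections~\ref{geometry} and~\ref{transfer} reduce the question to the Hilbert-Schmidt norm of a matrix. In Section~\ref{before}, we show that, for every $X$:
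\begin{displaymath}
M (\sigma, T) = O (T^{\max \{2 (\delta - \sigma), \, \kappa/2\} + \eps}), \qquad \delta/2 < \sigma \leq \delta .
\end{displaymath}
Since $\kappa/2 < \delta$, the exponent is less than $\delta$ for every $\sigma > \delta/2$. In Section~\ref{through}, we show that \eqref{dyatlov} itself holds for $\sigma > \kappa/2$. It therefore holds for all $\sigma \in (\delta/2, \delta]$ when $\delta \geq 3 \kappa/4$. We also show there that, if the cusps have rank one, and so for all surfaces:
\begin{displaymath}
N (\sigma, T) = O (T^{1 + 2 (\delta - \sigma) + \eps}), \qquad \delta/2 < \sigma \leq \delta .
\end{displaymath}
We do not reach \eqref{dyatlov} in unit windows when $\delta - \kappa/4 < \sigma \leq \kappa/2$. There our exponent is $\kappa/2$.
\smallskip

Part of the proof has a counterpart in the work of Lef\`evre, Li, Queff\'elec and Rodr{\'\i}guez-Piazza on lens maps (\cite{lens}, Section~2, which builds on \cite{Parf}). A lens map fails to contract uniformly at its two contact points with the circle. To approximate its composition operator, these authors pass to the functions which vanish to high order on a net of the image, and they control what remains near the contact points by the size of the dyadic windows there. They also show how to exploit the Hilbert-Schmidt norm of a well chosen factor of the operator. We deal with a sum of weighted composition operators whose symbols belong to $\Gamma$. The contact points are now the parabolic points, and the windows around them are small because $\delta > \kappa/2$.

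Several tools are borrowed. Discretizing a transfer operator at scale $1/T$ is due to \cite{GLZ}, and stopping its branches at a given size to \cite{DZ}. Resonances are counted by Hilbert-Schmidt norms in \cite{Naud}, \cite{Dy} and \cite{So23}, and we average in $\Im s$ as in \cite{Naud} and \cite{So23}. The continuation of parabolic sums by Taylor's formula goes back to \cite{Mayer} (see also \cite{NPS}). Our own contribution is the choice of the branches inside the cusps, with the resulting estimates, in a construction which needs neither a Markov partition nor a zeta function.
\medskip

We end this introduction with our convention on multiplicities, which is that of \cite{BG}.
\begin{definition}
The \emph{multiplicity} of a resonance $s_0$ is the rank of the residue of $R_X (s) \colon C_c^\infty (X) \to C^\infty (X)$ at $s_0$. In $M (\sigma, T)$ and $N (\sigma, T)$, resonances are counted with multiplicity.
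\end{definition}

\section{The limit set near the parabolic points} \label{geometry}

We identify ${\mathbb H}^{n+1}$ with the unit ball $\B$ of $\R^{n+1}$, and set $B (x, t) = \{y \in \Bb \, ; \ |y - x| \leq t\}$ and $\langle v \rangle = 1 + |v|$. In this section, the constants in $\lesssim$ and $\approx$ depend only on $\Gamma$.

For $g \in \Gamma$, let $|g'|$ be its conformal factor, $a = g^{-1} 0$, and
\begin{displaymath}
[x, a]^2 = 1 - 2 x \cdot a + |x|^2 |a|^2 = |x - a|^2 + (1 - |x|^2) (1 - |a|^2) .
\end{displaymath}
One has (\cite{Ahl}), for some orthogonal matrix $O$:
\begin{gather}
|g' (x)| = \frac{1 - |a|^2}{[x, a]^2} \, , \qquad g x = g 0 + (1 - |a|^2) \frac{O (x - |x|^2 a)}{[x, a]^2} \, , \label{mobius} \\
|g x - g y|^2 = |g' (x)| \, |g' (y)| \, |x - y|^2 , \qquad 1 - |g x|^2 = |g' (x)| (1 - |x|^2) . \label{chord}
\end{gather}
We set $\rho_g = \e^{- \dist (0, g 0)}$, for the hyperbolic distance. Thus $\rho_g \approx 1 - |a|^2$ and $|g'| \gtrsim \rho_g$ on $\Bb$. We say that $g$ is \emph{tame} at $x$ if $|g' (x)| \lesssim \rho_g$.

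\begin{lemma} \label{tame}
1) If $g$ is tame at $x$, then $|\partial^\nu g (x)| \leq C_\nu \rho_g$ and $\big| \partial^\nu \log |g'| (x) \big| \leq C_\nu$ for every multi-index $\nu \neq 0$.

2) If $y \in \Bb$ and $|y - g 0| \lesssim \rho_g$, then $g$ is tame at $g^{-1} y$.
\end{lemma}

\noindent{\bf Proof.} Tameness means that $[x, a] \approx 1$, so 1) follows from \eqref{mobius}. In 2), we have $[y, g 0] \lesssim \rho_g$, hence $|(g^{-1})' (y)| \gtrsim 1/\rho_g$. \qed
\medskip

We shall use three classical facts. Let $\cal C$ be the convex hull of $\Lambda$. After a conjugation, we may assume that $0 \in \cal C$.
\smallskip

(A) One has $\# \{g \in \Gamma \, ; \ \rho_g \geq t\} \lesssim t^{- \delta}$ for $t > 0$ (\cite{Sul79}), and $\kappa/2 < \delta \leq n$ (\cite{Be}, \cite{DOP}).
\smallskip

(B) There are a $\Gamma$-equivariant family of disjoint open horoballs $H_q$, based at the parabolic fixed points $q$ and not containing $0$, and a number $R_0$, such that every point of ${\cal C} \setminus \bigcup_q H_q$ is within distance $R_0$ of $\Gamma 0$ (\cite{Bow}).
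\smallskip

(C) Let $p$ be a parabolic fixed point. The map $\iota (x) = (x - p)/|x - p|^2$ sends $\Bb \setminus \{p\}$ onto the half-space $\{Y \cdot p \leq - 1/2\}$. There are a point $b$ of its boundary, a linear subspace $Z \perp p$ of dimension at most $\kappa$, a lattice $L$ of $Z$, and a subgroup $\{\tau_v \, ; \ v \in L\}$ of finite index in the stabilizer of $p$, such that
\begin{equation} \label{screw}
\iota (\tau_v x) = v + b + O_v (\iota (x) - b) .
\end{equation}
Here $v \mapsto O_v$ is a homomorphism into the orthogonal matrices fixing $Z$ pointwise and fixing $p$. Moreover, $\iota (\Lambda \setminus \{p\})$ stays at bounded distance from $Z$ (\cite{Bow}; \cite{GM}, Section~2).
\smallskip

Write $H_q = \{z \, ; \ |z - q|^2 < d_q (1 - |z|^2)\}$, so that $d_q = \e^{- \dist (0, H_q)}$. The point where the ray $[0, q)$ enters $H_q$ belongs to ${\cal C} \setminus \bigcup H_{q'}$. We choose $g_q \in \Gamma$ such that $g_q 0$ is within distance $R_0$ of it. Then $p = g_q^{-1} q$ belongs to the finite set $P = \{p \, ; \ d_p \geq \e^{- R_0}\}$. \emph{Whenever $q$ is given, $p$ denotes this point, and $\iota, Z, L, \tau_v$ refer to it.} The pair $(g_q, p)$ determines $q$. Hence, using (A):
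\begin{equation} \label{horoballs}
\rho_{g_q} \approx d_q, \qquad |g_q 0 - q| \lesssim d_q , \qquad \# \{q \, ; \ d_q \geq t\} \lesssim t^{- \delta} .
\end{equation}
Since $\delta > \kappa/2$, a dyadic decomposition gives:
\begin{equation} \label{sumq}
\sum_{d_q \geq r} (d_q / r)^{\kappa/2} \lesssim r^{- \delta} .
\end{equation}

Let $K$ be the closed hyperbolic ball of center $0$ and radius $1$, and let $p \in P$. As $\Gamma 0 \subset {\cal C} \setminus H_p$, it follows from (C) that $\iota (\Gamma K)$ also stays at bounded distance from $Z$. Take the product of a cut-off function of the distance to $b + Z$ and of a compactly supported function of the $Z$-coordinate whose $L$-translates add up to $1$. We obtain a function $\omega_p \in C^\infty (\Bb)$, $\omega_p \geq 0$, whose support $S_p$ does not contain $p$, such that:
\begin{equation} \label{omega}
\sum_{v \in L} \omega_p \circ \tau_v^{-1} = 1 \qquad \text{on } \Gamma K \cup (\Lambda \setminus \{p\}) .
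\end{equation}
For $x \in S_p \cup \{0\}$, \eqref{screw} gives $|\iota (\tau_v x)| \approx \langle v \rangle$, and therefore:
\begin{equation} \label{tauv}
|\tau_v x - p| \approx \langle v \rangle^{-1}, \qquad |\tau_v' (x)| = \frac{|\iota (x)|^2}{|\iota (\tau_v x)|^2} \approx \langle v \rangle^{-2} .
\end{equation}
In particular, $\rho_{\tau_v} \approx \langle v \rangle^{-2}$ and $\tau_v$ is tame on $S_p$.
\medskip

Now let $0 < r < 1$, and let $(x_i)_{i \in I}$ be points of $\Lambda$ at mutual distances at least $r$. We call $Q_i = B (x_i, 2r)$ a \emph{cell}. Let $z_i = \frac{1 - r}{1 + r} x_i$ be the point of the ray $[0, x_i)$ at hyperbolic distance $\log (1/r)$ from $0$. We split $I$ into the sets $I_q = \{i \, ; \ z_i \in H_q\}$ and the set $I_0$ of the remaining indices.

\begin{lemma} \label{cells}
1) For $i \in I_0$, there is $g_i \in \Gamma$, tame on $g_i^{-1} Q_i$, with $\rho_{g_i} \approx r$.

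2) If $i \in I_q$, then $d_q \geq r$, $g_q$ is tame on $g_q^{-1} Q_i$ and at $p$, and
\begin{equation} \label{pullback}
g_q^{-1} Q_i \subset B (p, C \sqrt{r/d_q}) .
\end{equation}

3) One has $\# I_q \lesssim (d_q/r)^{\kappa/2}$ and $\# I \lesssim r^{- \delta}$.

4) For $p \in P$ and $\sqrt r \leq t \lesssim 1$, one has $\# \{i \, ; \ x_i \in B (p, t)\} \lesssim t^{2 \delta - \kappa} r^{- \delta}$.
\end{lemma}

The estimate of $\# I$ is a form of the theorem of Stratmann and Urba\'nski (\cite{SU}) on the box dimension of $\Lambda$. Assertion 4) is our estimate of the windows at a contact point.
\smallskip

\noindent{\bf Proof.} 1) By (B), we can choose $g_i 0$ within distance $R_0$ of $z_i$. Then $\rho_{g_i} \approx r$ and $|g_i 0 - x_i| \lesssim r$, and Lemma~\ref{tame} applies.

2) We have $\dist (0, H_q) \leq \log (1/r)$, that is $d_q \geq r$. Moreover $|z_i - q|^2 \leq 4 r d_q$ and $|z_i - x_i| \leq 2 r$, so that $Q_i \subset B (q, 6 \sqrt{r d_q})$. By \eqref{horoballs} and Lemma~\ref{tame}, $g_q$ is tame on the preimage of this ball. On the ball, $g_q^{-1}$ thus multiplies distances by a factor $\approx 1/d_q$, according to \eqref{chord}. This gives \eqref{pullback}.

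3) By (C), every $x \in \Lambda$ is within $C |x - p|^2$ of the affine space $p + Z$. Hence, for $h \lesssim 1$:
\begin{equation} \label{flat}
\text{a $ch$-separated subset of } \Lambda \cap B (p, C \sqrt h) \text{ has } O (h^{- \kappa/2}) \text{ points.}
\end{equation}
With $h = r/d_q$, this applies to the points $g_q^{-1} x_i$, $i \in I_q$, and bounds $\# I_q$. A given $g$ is equal to $g_i$ for a bounded number of $i \in I_0$, so $\# I_0 \lesssim r^{- \delta}$ by (A). We conclude with \eqref{sumq}.

4) By \eqref{flat}, the ball $B (p, \sqrt r)$ contains $O (r^{- \kappa/2})$ of the points, and $r^{- \kappa/2} \leq t^{2 \delta - \kappa} r^{- \delta}$. By \eqref{omega} and \eqref{tauv}, each of the other points of $B (p, t)$ belongs to a set $\tau_v S_p$ with $1/t \lesssim \langle v \rangle \lesssim r^{- 1/2}$. The points in $\tau_v S_p$ are sent by $\tau_v^{-1}$ onto a $c r \langle v \rangle^2$-separated subset of $\Lambda$. By 3), there are $O ((r \langle v \rangle^2)^{- \delta})$ of them. Finally, $\sum_{\langle v \rangle \gtrsim 1/t} \langle v \rangle^{- 2 \delta} \lesssim t^{2 \delta - \kappa}$. \qed

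\section{Approximation of a transfer operator} \label{transfer}

We fix $0 < \eps \leq 1/2$ and an integer $k \geq 20 n/\eps$. From now on, constants may depend on $\Gamma$, $\eps$, $k$ and $\sigma$, but not on the large parameter $T$. We set:
\begin{gather*}
r = T^{- 1 - \eps}, \qquad V = T^{1 + 2 \eps}, \\
\Omega = \{s \, ; \ 0 < \Re s < k + 1, \ T/2 < \Im s < 3 T\} .
\end{gather*}
Note that $1/r \leq V \leq T^2$. On $C^k (\Bb)$, we consider the norms and the weighted composition operators
\begin{displaymath}
\| u \|_\lambda = \max_{|\nu| \leq k} \lambda^{- |\nu|} \| \partial^\nu u \|_\infty , \qquad W_{g, s} u = |g'|^s \, (u \circ g) .
\end{displaymath}
Operator norms refer to $\| \cdot \|_T$. One has $W_{g \tau, s} = W_{\tau, s} W_{g, s}$.

\begin{lemma} \label{leibniz}
If $g$ is tame at $x$, $s \in \Omega$, $\lambda \geq T$ and $|\nu| \leq k$, then:
\begin{displaymath}
\lambda^{- |\nu|} |\partial^\nu (W_{g, s} u) (x)| \lesssim \rho_g^{\Re s} \max_{|\mu| \leq |\nu|} (\rho_g/\lambda)^{|\mu|} |\partial^\mu u (g x)| .
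\end{displaymath}
\end{lemma}

\noindent{\bf Proof.} By Lemma~\ref{tame}, the derivatives of order $j$ of $|g'|^s$ at $x$ are $O (\rho_g^{\Re s} T^j)$, and those of $u \circ g$ are $O (\max_{|\mu| \leq j} \rho_g^{|\mu|} |\partial^\mu u (g x)|)$. It remains to apply the Leibniz rule. \qed
\medskip

The next lemma shows that the part of a cusp beyond $|v| = V$ can be neglected. Let $\Psi \colon [0, \infty) \to [0, 1]$ be smooth, equal to $1$ on $[0, 1]$ and to $0$ on $[2, \infty)$.

\begin{lemma} \label{tail}
Let $p \in P$. The series
\begin{displaymath}
{\cal R}_{p, s} U = \omega_p \sum_{v \in L} \big( 1 - \Psi (|v|/V) \big) \, W_{\tau_v, s} U ,
\end{displaymath}
which converges for $\Re s > n$, extends to a holomorphic family of operators on $C^k (\Bb)$, $s \in \Omega$, and $\| {\cal R}_{p, s} U \|_T \lesssim T^{2 n - k \eps} \| U \|_{1/r}$.
\end{lemma}

\noindent{\bf Proof.} The convergence follows from \eqref{tauv} and Lemma~\ref{leibniz}. Let $\| U \|_{1/r} \leq 1$, and write $U (y) = \sum_{|\nu| < k} c_\nu (y - p)^\nu + U_1 (y)$, where $|c_\nu| \leq r^{- k}$ and $|\partial^\mu U_1 (y)| \lesssim r^{- k} |y - p|^{k - |\mu|}$. For $|v| \geq V$, Lemma~\ref{leibniz} gives $\| \omega_p W_{\tau_v, s} U_1 \|_T \lesssim (r |v|)^{- k}$. The series for $U_1$ thus converges uniformly on $\Omega$, and its sum is $O (V^n (r V)^{- k}) = O (T^{2 n - k \eps})$.

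It is now enough to prove that the series for $(y - p)^\nu$ continues to $\Omega$ and is $O (T^{- B})$ there, for every $B$. By \eqref{screw}, the image of this monomial under $W_{\tau_v, s}$ is
\begin{displaymath}
|\iota (x)|^{2 s} \, \Phi_s (v + y_v (x)), \qquad \text{where } \Phi_s (Y) = Y^\nu |Y|^{- 2 s - 2 |\nu|}
\end{displaymath}
and $y_v (x) = b + O_v (\iota (x) - b)$. On $S_p$, the function $y_v$ and its derivatives are bounded uniformly in $v$. Also, $\| \omega_p |\iota|^{2 s} \|_T \lesssim 1$.

We expand $\Phi_s (v + y)$ in powers of $y$, up to order $m - 1$, with $m > k$. The derivatives of order $m$ of $\Phi_s$ are $O ((T/|Y|)^m)$ for $|Y| \geq 1$. Hence the remainders, with their derivatives of order at most $k$, have a sum over $|v| \geq V$ which is $O (V^n T^{- 2 \eps m})$. This is $O (T^{- B})$ for $m$ large.

The matrices $O_v$ commute, so their entries are linear combinations of finitely many unitary characters of $L$. The other terms of the expansion are therefore finite linear combinations of sums
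\begin{displaymath}
\sum_{v \in L} \e^{2 \pi i \theta \cdot v} f (v), \qquad f (v) = \big( 1 - \Psi (|v|/V) \big) \, |v|^{- \alpha} \, \Theta (v/|v|) ,
\end{displaymath}
with coefficients which are polynomials in $s$ and $\iota (x)$. Here $\theta \in Z$, the smooth function $\Theta$ and the integer $\alpha - 2 s \geq 0$ range over finite sets independent of $T$.

Let $l = \dim Z$. For $\Re \alpha > l$, Poisson's formula turns such a sum into a constant multiple of $\sum_{w \in L^*} \hat f (w - \theta)$. For $\xi \neq 0$, we have $\hat f (\xi) = (- 4 \pi^2 |\xi|^2)^{- j} \widehat{\Delta^j f} (\xi)$. If $2 j > n$, the right-hand side is holomorphic in $s \in \Omega$ and is $O (|\xi|^{- 2 j} V^n T^{- 4 \eps j})$. So the terms with $w \neq \theta$ are acceptable, for $j$ large. If $\theta \in L^*$, there remains, in polar coordinates and after an integration by parts:
\begin{displaymath}
\hat f (0) = c_\Theta \, \frac{V^{l - \alpha}}{l - \alpha} \int_1^2 \Psi' (t) \, t^{l - \alpha} \, dt .
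\end{displaymath}
This is holomorphic in $s \in \Omega$. It is $O (T^{- B})$ for every $B$, because $\Psi'$ is smooth with compact support in $(0, \infty)$ and $\Im \alpha \approx T$. \qed
\medskip

We take for $(x_i)_{i \in I}$ a \emph{maximal} $r$-separated subset of $\Lambda$, so that $\# I \lesssim T^{2 n}$. Let $\psi$ be a smooth function, equal to $1$ for $|x| \leq 1$ and supported in $|x| \leq 2$. Set $\psi_i (x) = \psi ((x - x_i)/r)$ and, after ordering $I$, $\phi_i = \psi_i \prod_{j < i} (1 - \psi_j)$. The cells have bounded overlap. Hence $\| \phi_i \|_{1/r} \lesssim 1$, $\phi_i$ is supported in $Q_i$, and $\sum \phi_i = 1$ near $\Lambda$.

To each cell, we attach a finite set $G_i \subset \Gamma$ of \emph{branches} and an operator ${\cal T}_{i, s}$. The construction depends on a threshold $d_*$, equal either to $T^{- \eps}$ or to $0$.
\smallskip

a) If $i \in I_0$, then $G_i = \{g_i\}$ and ${\cal T}_{i, s} = W_{g_i, s}$.
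\smallskip

b) If $i \in I_q$ and $d_q \leq d_*$, we \emph{stop before the cusp}: $G_i = \{g_q\}$ and ${\cal T}_{i, s} = W_{g_q, s}$.
\smallskip

c) If $i \in I_q$ and $d_q > d_*$, we \emph{go through the cusp}: $G_i$ is the set of the $g = g_q \tau_v$ such that $|v| \leq 2 V$ and $g S_p$ meets $Q_i$, and
\begin{displaymath}
{\cal T}_{i, s} = \sum_{g_q \tau_v \in G_i} \Psi (|v|/V) \, \omega_p \, W_{g_q \tau_v, s} .
\end{displaymath}

In case c), let $g = g_q \tau_v$ and $x \in S_p$ with $g x \in Q_i$. Lemma~\ref{cells} and \eqref{tauv} give $|g' (x)| \approx d_q \langle v \rangle^{-2}$ and $\langle v \rangle^{-1} \lesssim \sqrt{r/d_q}$. Since $\rho_g \geq \rho_{g_q} \rho_{\tau_v}$, the map $g$ is tame at $x$, and:
\begin{equation} \label{late}
\rho_g \approx d_q \langle v \rangle^{-2} \lesssim r .
\end{equation}
In all three cases, we thus have $\# G_i \lesssim T^{2 n}$, and $\rho_g \lesssim T^{- \eps} = r T$ for $g \in G_i$. For $u$ supported in $Q_i$, Lemma~\ref{leibniz} gives:
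\begin{equation} \label{column}
\| {\cal T}_{i, s} u \|_T \lesssim \Big( \sum_{g \in G_i} \rho_g^{\Re s} \Big) \| u \|_{1/r} \lesssim T^{2 n - \eps \Re s} \| u \|_{1/r} .
\end{equation}

Our \emph{transfer operator} is
\begin{displaymath}
{\cal L}_s f = \sum_{i \in I} {\cal T}_{i, s} (\phi_i f) + \sum_{d_q > d_*} \sum_{i \in I_q} {\cal R}_{p, s} W_{g_q, s} (\phi_i f) .
\end{displaymath}
We now separate from it a part of finite rank. The remaining part involves only Taylor remainders at the points of the net, and the tails of Lemma~\ref{tail}. For $i \in I$ and $|\nu| < k$, set:
\begin{displaymath}
J f = \big( T^{- |\nu|} \partial^\nu f (x_i) \big)_{i, \nu} , \qquad e_{i, \nu} (x) = \phi_i (x) \, \frac{T^{|\nu|} (x - x_i)^\nu}{\nu !} \, \cdot
\end{displaymath}
Then $\| e_{i, \nu} \|_{1/r} \lesssim 1$ and $\| J f \|_\infty \leq \| f \|_T$. By Taylor's formula:
\begin{displaymath}
\Big\| \phi_i f - \sum_\nu (J f)_{i, \nu} \, e_{i, \nu} \Big\|_{1/r} \lesssim (r T)^k \| f \|_T = T^{- k \eps} \| f \|_T .
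\end{displaymath}
Also, $\| W_{g_q, s} (\phi_i f) \|_{1/r} \lesssim \| f \|_T$ for $i \in I_q$, by Lemma~\ref{leibniz} with $\lambda = 1/r$. Let $F_s c = \sum c_{i, \nu} {\cal T}_{i, s} e_{i, \nu}$. From \eqref{column} and Lemma~\ref{tail}, we get:
\begin{equation} \label{split}
{\cal L}_s = E_s + F_s J , \qquad \| E_s \| \lesssim T^{4 n - k \eps} \leq T^{- 16 n} ,
\end{equation}
with $E_s$ and $F_s$ holomorphic in $\Omega$. For $T$ large, we can define the square matrices
\begin{displaymath}
A (s) = J ({\rm Id} - E_s)^{-1} F_s , \qquad A^0 (s) = J F_s .
\end{displaymath}
Their size is $O (T^{2 n})$. By \eqref{column} and \eqref{split}, with $\| \cdot \|_2$ the Hilbert-Schmidt norm:
\begin{equation} \label{entries}
\| A (s) \|_2 \lesssim T^{4 n - \eps \Re s} , \qquad \text{the entries of } A (s) - A^0 (s) \text{ are } O (T^{- 14 n}) .
\end{equation}

\begin{proposition} \label{count}
Let $\eps < \sigma \leq \delta$ and $\sigma_0 = \sigma - \eps$. For $T$ large and $T \leq T' \leq 2 T$, one has, for both choices of $d_*$:
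\begin{displaymath}
M (\sigma, T') \lesssim 1 + \iint_{\Pi (T')} \log^+ \big| \det ({\rm Id} - A (s)^2) \big| ,
\end{displaymath}
where the integral is taken for the area measure on the rectangle
\begin{displaymath}
\Pi (T') = \{s \, ; \ \sigma_0 < \Re s < k + 1, \ |\Im s - T'| < 2\} .
\end{displaymath}
\end{proposition}

\noindent{\bf Proof.} Let $D (s) = \det ({\rm Id} - A (s)^2)$. For $\Re s \geq k$, \eqref{entries} gives $\| A (s) \|_2 \leq 1/2$. The eigenvalues $\lambda_j$ of $A (s)$ then satisfy $\sum |\lambda_j|^2 \leq 1/4$, so that $|D (s)| \geq 3/4$. We first show that the multiplicity of a resonance $s_0 \in \Omega$ is at most the order of vanishing of $D$ at $s_0$.
\smallskip

For $\Re s > n$ and $f \in C^k (\Bb)$, define a continuous function on $K$ by the absolutely convergent series
\begin{displaymath}
(\mu_s f) (w) = \sum_{\gamma \in \Gamma} (1 - |\gamma w|^2)^s f (\gamma w) .
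\end{displaymath}
By \eqref{chord}, $\mu_s W_{g, s} = \mu_s$ for every $g \in \Gamma$. It follows that $\mu_s (\omega_p W_{g, s} u) = \mu_s \big( (\omega_p \circ g^{-1}) u \big)$. By \eqref{omega}, the functions $\omega_p \circ (g_q \tau_v)^{-1}$, $v \in L$, add up to $1$ on $\Gamma K$. Hence $\mu_s {\cal L}_s f = \sum_i \mu_s (\phi_i f)$, that is:
\begin{equation} \label{renewal}
\mu_s ({\rm Id} - {\cal L}_s) f = \mu_s \Big( \big( 1 - \sum \phi_i \big) f \Big) =: \beta_s f .
\end{equation}
Only finitely many sets $\gamma K$ meet the support of $1 - \sum \phi_i$. So $\beta_s \colon C^k (\Bb) \to C (K)$ is given by a finite sum, and is entire in $s$.

Every element of $C_c^\infty (X)$ is of the form $\varphi^\Gamma = \sum_\gamma \varphi \circ \gamma$, with $\varphi \in C_c^\infty (\B)$. The explicit kernel of the resolvent $R_0$ of ${\mathbb H}^{n+1}$ (\cite{GM}, Section~3.1) shows that $R_0 (s) \varphi = (1 - |x|^2)^s f_s$, where $s \mapsto f_s \in C^k (\Bb)$ is holomorphic off the real axis. For $\Re s > n$, the lift of $R_X (s) \varphi^\Gamma$ to $\B$ is $\sum_\gamma (R_0 (s) \varphi) \circ \gamma$, and its restriction to $K$ is $\mu_s f_s$. Now, with $N_s = ({\rm Id} - E_s)^{-1}$, \eqref{split} gives, wherever ${\rm Id} - A (s)$ is invertible:
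\begin{displaymath}
({\rm Id} - {\cal L}_s)^{-1} = N_s + N_s F_s ({\rm Id} - A (s))^{-1} J N_s .
\end{displaymath}
Together with \eqref{renewal}, this yields
\begin{equation} \label{resolvent}
\big( R_X (s) \varphi^\Gamma \big)_{\mid K} = \beta_s N_s f_s + \beta_s N_s F_s ({\rm Id} - A (s))^{-1} J N_s f_s ,
\end{equation}
first for $\Re s > k$, and then in all of $\Omega$ by analytic continuation.

Let $\cal O$ be the ring of germs of holomorphic functions at $s_0$, and $d$ the size of $A$. The linear map
\begin{displaymath}
{\cal O}^d \ni c \longmapsto {\rm Res}_{s_0} \, \beta_s N_s F_s ({\rm Id} - A (s))^{-1} c (s)
\end{displaymath}
vanishes on $({\rm Id} - A) {\cal O}^d$. By the Smith normal form, the codimension of this subspace is the order of $\det ({\rm Id} - A)$ at $s_0$, which is at most that of $D$. By \eqref{resolvent}, this order bounds the dimension of the range of ${\rm Res}_{s_0} R_X$, after restriction to $K$. But the equation $(\Delta_X - s (n - s)) R_X (s) = {\rm Id}$ shows that this range is annihilated by a power of $\Delta_X - s_0 (n - s_0)$. It thus consists of real-analytic functions, and restriction to $K$ is injective on it. This proves our claim.
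\smallskip

Non-real resonances satisfy $\Re s \leq n/2$. It remains to count the zeros of $D$ in the box $\sigma \leq \Re s \leq k$, $|\Im s - T'| \leq 1$. Choose an open rectangle $\Pi'$, of fixed shape, containing this box and relatively compact in $\Pi (T')$. Map it conformally onto the disk, sending $k + i T'$ to $0$. By Jensen's formula, the number of zeros is $O (1 + \sup_{\Pi'} \log^+ |D|)$. Since $\log^+ |D|$ is subharmonic, this supremum is at most a constant times its integral over $\Pi (T')$. \qed
\medskip

The determinant will be estimated through approximation numbers.

\begin{lemma} \label{weyl}
If a matrix $A$ is similar to $A' + A''$, with ${\rm rank}\, A'' \leq m$, then:
\begin{displaymath}
\log |\det ({\rm Id} - A^2)| \leq \| A' \|_2^2 + m \log (1 + \| A' + A'' \|^2) .
\end{displaymath}
\end{lemma}

\noindent{\bf Proof.} Let $\lambda_j$ be the eigenvalues of $A$ and $a_j$ the approximation numbers of $A' + A''$. By Weyl's inequality (\cite{Simon}, Chapter~1), $\prod (1 + |\lambda_j|^2) \leq \prod (1 + a_j^2)$. For $j \leq m$, we bound $a_j$ by the norm, and for the other indices we use $a_{m + j} \leq a_j (A')$. \qed

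\section{Stopping before the cusps} \label{before}

We can now prove our main result.

\begin{theorem} \label{main}
Let $X$ be a non-elementary geometrically finite hyperbolic manifold of infinite volume, whose cusps have rank at most $\kappa < 2\delta$. For $\delta/2 < \sigma \leq \delta$ and $\eta > 0$, there is a constant $C$ such that:
\begin{displaymath}
M (\sigma, T) \leq C \, T^{\max \{2 (\delta - \sigma), \, \kappa/2\} + \eta} , \qquad T \geq 1 .
\end{displaymath}
In particular, for every $\sigma > \delta/2$, there is $m < \delta$ such that $M (\sigma, T) = O (T^m)$ and $N (\sigma, T) = O (T^{1 + m})$.
\end{theorem}

Recall that, by (A), the largest rank of a cusp always satisfies $\kappa < 2 \delta$. For $\kappa = 0$, we recover \eqref{dyatlov}.

The branches $g_q$ contract less than the branches $g_i$, and give larger entries in $A^0 (s)$. The point of the proof is that these entries occur only in the rows indexed by a small window around $p$.
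\smallskip

\noindent{\bf Proof.} We take $\eps < \sigma$ small and $d_* = T^{- \eps}$. Let $s \in \Pi (T)$, so that $\Re s > \sigma_0$. We consider in turn the columns $(i, \nu)$ of $A^0 (s)$ of the three types.
\smallskip

a) If $i \in I_0$, the entries are $O (r^{\sigma_0})$, by \eqref{column}. There are $O (r^{- \delta})$ rows and columns. These columns contribute $O (r^{2 \sigma_0 - 2 \delta})$ to the square of the Hilbert-Schmidt norm.
\smallskip

b) Fix $q$ with $r \leq d_q \leq T^{- \eps}$. For $i \in I_q$, the entry in the row $(j, \mu)$ is $O (d_q^{\sigma_0})$, and it vanishes unless $g_q x_j \in Q_i$. For a given $j$, this happens for a bounded number of $i$. By \eqref{pullback}, it can happen only if $x_j \in B (p, C \sqrt{r/d_q})$. By 4) of Lemma~\ref{cells}, the columns with $i \in I_q$ thus contribute at most a constant times
\begin{displaymath}
d_q^{2 \sigma_0} \, (r/d_q)^{\delta - \kappa/2} \, r^{- \delta} = r^{- \kappa/2} \, d_q^{2 \sigma_0 - \delta + \kappa/2} .
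\end{displaymath}
We sum over $q$, using \eqref{horoballs}. With $t$ running over the powers of $2$ in $[r/2, 1]$, the total is at most a constant times
\begin{displaymath}
r^{- \kappa/2} \sum_t t^{2 \sigma_0 - 2 \delta + \kappa/2} \lesssim \big( r^{2 \sigma_0 - 2 \delta} + r^{- \kappa/2} \big) \log T .
\end{displaymath}

c) There are $O (T^{\eps \delta})$ points $q$ with $d_q > T^{- \eps}$, and $\# I_q \lesssim r^{- \kappa/2}$ for each of them. The corresponding columns form a matrix $A''$ of rank $O (T^{\eps \delta} r^{- \kappa/2})$.
\smallskip

We apply Lemma~\ref{weyl} with $A' = A (s) - A''$. In view of \eqref{entries}, we obtain:
\begin{displaymath}
\log |\det ({\rm Id} - A (s)^2)| \lesssim \big( r^{- 2 (\delta - \sigma + \eps)} + T^{\eps \delta} r^{- \kappa/2} \big) \log T .
\end{displaymath}
By Proposition~\ref{count}, the same bound holds for $M (\sigma, T)$, when $T$ is large. Since $r = T^{- 1 - \eps}$, this gives the first assertion, for $\eps$ small enough. The second one follows by summation, since the resonances are symmetric with respect to the real axis and have no accumulation point. \qed

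\section{Going through the cusps} \label{through}

The term $\kappa/2$ in Theorem~\ref{main} is the price for handling the largest horoballs by their rank only. It matters when $\sigma > \delta - \kappa/4$. We now remove it in two situations.

\begin{theorem} \label{right}
If $\max \{\delta/2, \kappa/2\} < \sigma \leq \delta$, then, for every $\eta > 0$:
\begin{displaymath}
M (\sigma, T) = O (T^{2 (\delta - \sigma) + \eta}) .
\end{displaymath}
If $\delta \geq 3 \kappa/4$, this holds for all $\sigma \in (\delta/2, \delta]$.
\end{theorem}

\begin{theorem} \label{surfaces}
Suppose that all the cusps of $X$ have rank one, as is the case when $X$ is a surface. Then, for $\delta/2 < \sigma \leq \delta$ and $\eta > 0$:
\begin{displaymath}
N (\sigma, T) = O (T^{1 + 2 (\delta - \sigma) + \eta}) .
\end{displaymath}
\end{theorem}

In this section, we take $d_* = 0$, so that case b) does not occur. Both proofs rest on the following lemma.

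\begin{lemma} \label{pressure}
For $\alpha > \kappa/2$, one has $\sum_{i \in I} \sum_{g \in G_i} \rho_g^\alpha \lesssim r^{\alpha - \delta}$.
\end{lemma}

\noindent{\bf Proof.} The indices $i \in I_0$ contribute $O (r^{\alpha - \delta})$. Fix $q$ and $g = g_q \tau_v$. By \eqref{chord} and \eqref{late}, the set $g S_p \cap \bigcup_{i \in I_q} Q_i$ has diameter $O (r)$. Hence $g$ belongs to $G_i$ for a bounded number of $i \in I_q$. Using \eqref{late} again, we get:
\begin{displaymath}
\sum_{i \in I_q} \sum_{g \in G_i} \rho_g^\alpha \lesssim d_q^\alpha \sum_{\langle v \rangle \gtrsim \sqrt{d_q/r}} \langle v \rangle^{- 2 \alpha} \lesssim r^\alpha (d_q/r)^{\kappa/2} .
\end{displaymath}
The lemma follows from \eqref{sumq}. \qed
\medskip

\noindent{\bf Proof of Theorem~\ref{right}.} Take $\eps$ so small that $\sigma_0 = \sigma - \eps > \kappa/2$. Define $w_i > 0$ by
\begin{displaymath}
w_i^2 = T^{- 4 n} + \sum_{g \in G_i} \rho_g^{\sigma_0} .
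\end{displaymath}
For $s \in \Pi (T)$, the entries of the column $(i, \nu)$ of $A (s)$ are $O (w_i^2)$, by \eqref{column} and \eqref{entries}. Multiply the row $(j, \mu)$ by $w_j$ and divide the column $(i, \nu)$ by $w_i$. We obtain a matrix $A'$, similar to $A (s)$, whose entries are $O (w_i w_j)$. By Lemma~\ref{pressure}:
\begin{displaymath}
\| A' \|_2 \lesssim \sum_i w_i^2 \lesssim r^{\sigma_0 - \delta} .
\end{displaymath}
Lemma~\ref{weyl}, with $A'' = 0$, and Proposition~\ref{count} give $M (\sigma, T) \lesssim r^{- 2 (\delta - \sigma + \eps)}$, which proves the first assertion. If $\delta \geq 3 \kappa/4$ and $\sigma \leq \kappa/2$, then $2 (\delta - \sigma) \geq \kappa/2$, and we use Theorem~\ref{main}. \qed
\medskip

When $\sigma \leq \kappa/2$, the sums over $v$ no longer converge absolutely, and we need cancellation. We find it by averaging in $\Im s$. For real numbers $\lambda_v$ and finitely many complex numbers $c_v$, one has the classical inequality:
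\begin{equation} \label{mean}
\int_{T/2}^{3 T} \Big| \sum_v c_v \e^{i t \lambda_v} \Big|^2 dt \lesssim T \sum_{|\lambda_v - \lambda_{v'}| \leq 1/T} |c_v| \, |c_{v'}| .
\end{equation}
Indeed, the indicator function of $[0, 3]$ is majorized by a multiple of $t^{-2} \sin^2 (t/2)$, whose Fourier transform is supported in $[-1, 1]$.
\medskip

\noindent{\bf Proof of Theorem~\ref{surfaces}.} Take $\eps$ so small that $2 \sigma_0 > \delta$. Then $2 \sigma_0 > \kappa/2$. Let $\sigma_0 < \sigma' < k + 1$, and let $a (s)$ be the entry of $A^0 (s)$ in the row $(j, \mu)$ and the column $(i, \nu)$. We claim that:
\begin{equation} \label{claim}
\int_{T/2}^{3 T} |a (\sigma' + i t)|^2 \, dt \lesssim T^{1 + 2 \eps} \sum_{g \in G_i} \rho_g^{2 \sigma_0} .
\end{equation}
For $i \in I_0$, this follows from \eqref{column}. Let $i \in I_q$. We may assume that $x_j \in S_p$, since $a (s) = 0$ otherwise. By the Leibniz rule, Lemma~\ref{tame} and \eqref{late}:
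\begin{displaymath}
a (s) = \sum_{l = 0}^{|\mu|} (s/T)^l \sum_v c_{l, v} \, |(g_q \tau_v)' (x_j)|^s .
\end{displaymath}
Here the inner sum runs over the $v$ such that $g_q \tau_v \in G_i$ and $g_q \tau_v x_j \in Q_i$, and the coefficients $c_{l, v}$ are bounded and independent of $s$. For these $v$, we have $|(g_q \tau_v)' (x_j)| \approx \rho_{g_q \tau_v}$.

We must study the frequencies $\lambda_v = \log |(g_q \tau_v)' (x_j)|$. The M\"obius map $g_q \circ \iota^{-1}$ sends the point $Y_q = \iota (g_q^{-1} \infty)$ to $\infty$. Its conformal factor is therefore a constant multiple of $|Y - Y_q|^{-2}$. Moreover, with $a_q = g_q^{-1} 0$, we have $|Y_q| = |a_q|/[p, a_q] \lesssim 1$, because $g_q$ is tame at $p$. By \eqref{screw}, we get, for a constant $c$ independent of $v$:
\begin{displaymath}
\lambda_v = c - 2 \log R_v , \qquad R_v = |\iota (\tau_v x_j) - Y_q| = |v| + O (1) .
\end{displaymath}
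Suppose that $|v|, |v'| \leq 2 V$ and $|\lambda_v - \lambda_{v'}| \leq 1/T$. Then $|R_v - R_{v'}| \lesssim V/T$, and so $\big| |v| - |v'| \big| \lesssim T^{2 \eps}$. Since $L$ has rank one, this leaves $O (T^{2 \eps})$ values of $v'$ for each $v$. Now \eqref{claim} follows from \eqref{mean} and from the inequality $2 |c_v| |c_{v'}| \leq |c_v|^2 + |c_{v'}|^2$.
\smallskip

We sum \eqref{claim} over the $O (r^{- \delta})$ rows and over all the columns. By Lemma~\ref{pressure} with $\alpha = 2 \sigma_0$, and by \eqref{entries}:
\begin{displaymath}
\int_{T/2}^{3 T} \| A (\sigma' + i t) \|_2^2 \, dt \lesssim T^{1 + 2 \eps} \, r^{2 \sigma_0 - 2 \delta} ,
\end{displaymath}
uniformly in $\sigma'$. By Lemma~\ref{weyl}, $\log^+ |\det ({\rm Id} - A (s)^2)| \leq \| A (s) \|_2^2$. We add the estimates of Proposition~\ref{count} for $T' = T, T + 1, \ldots$, up to $2 T$. The rectangles $\Pi (T')$ have bounded overlap. Hence the number of resonances with $\Re s \geq \sigma$ and $T \leq \Im s \leq 2 T$ is $O (T^{1 + 2 \eps} r^{- 2 (\delta - \sigma + \eps)})$. Taking $\eps$ small and summing over dyadic values of $T$, we obtain the theorem. \qed
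\medskip

\noindent{\bf Remark.} Suppose that $\delta < 3 \kappa/4$ and $\delta - \kappa/4 < \sigma \leq \kappa/2$. To obtain \eqref{dyatlov} by the construction of this section, one would need cancellation in the sums over $v$ for a fixed value of $\Im s$, at least on average over the points $x_j$. We have not been able to prove enough of it, and \eqref{dyatlov} remains open in that range.

\end{document}
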